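\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\DeclareMathOperator{\Var}{Var}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\floor}{\lfloor}{\rfloor}
\DeclarePairedDelimiter{\ceil}{\lceil}{\rceil}
\newcommand{\step}[1]{\medskip\par\noindent{\itshape #1.} }

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
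\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic Analysis of Regular Sequences in Independent Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Regular sequence, summatory function, joint spectral radius,
multiplicatively independent bases, entropy, central binomial coefficient}
\subjclass[2020]{11A63; 05A16, 11B85, 11K55, 37A35}

\begin{abstract}
We study the summatory function of a product of positive regular sequences whose
bases are pairwise multiplicatively independent. Its growth exponent is shown to
be the one predicted by statistical independence, provided that this prediction
exceeds the bound for a single summand given by the joint spectral radii. The
number of bases is arbitrary, and the bases may be small.

The upper bound extends the integer form of Furstenberg's intersection
conjecture, proved for two bases by Shmerkin and by Wu, to any number of bases.
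The lower bound shows that the exponent in this conjecture is attained as soon as
a vanishing proportion of exceptional digits is tolerated. Both bounds come from
one dichotomy for the entropy of simultaneous digit expansions.

Three applications are worked out:
\begin{itemize}
\item for $N^{0.0259\ldots+o(1)}$ integers $n<N$, the part of $\binom{2n}{n}$
composed of the primes $3$, $5$ and $7$ is $n^{o(1)}$;
\item for $N^{0.9815\ldots+o(1)}$ integers $n<N$, the binary and the ternary sum
of digits are asymptotically equal; and
\item Pascal's rhombus modulo $2$ and Pascal's triangle modulo $3$ have
uncorrelated row counts on the logarithmic scale.
\end{itemize}
\end{abstract}

\maketitle

\part{Introduction}

\section{Synopsis: The Objects of Interest and the Result}

A $q$-regular sequence $x(n)$ is obtained by multiplying matrices
$A_0,\dots,A_{q-1}$ in the order given by the $q$-ary digits of $n$. Heuberger
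and Krenn~\cite{HK} describe its summatory function. The eigenvalues of
$C=A_0+\dots+A_{q-1}$ give the main terms, and the joint spectral radius of the
matrices gives the error term. Products of $q$-regular sequences are $q$-regular,
so their theorem also describes correlations between such sequences.

This breaks down as soon as two different bases occur. The product of a
$2$-regular and a $3$-regular sequence has, in general, no linear representation
in any base. One expects the two factors to behave like independent random
variables. For unbounded or sparse sequences, however, the sum of the product is
carried by integers whose digits are atypical in both bases at once, and it is
hard to show that such integers exist.

We prove that the expectation is correct on the logarithmic scale. Let $x_i$ be a
positive $q_i$-regular sequence for $1\le i\le r$, with pairwise
multiplicatively independent bases. Then, roughly speaking,
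\begin{equation}\label{eq:synopsis}
  \frac1N\sum_{n<N}x_1(n)\dotsm x_r(n)
  =N^{o(1)}\prod_{1\le i\le r}\biggl(\frac1N\sum_{n<N}x_i(n)\biggr).
\end{equation}
The condition is the analogue of the one in~\cite{HK}: the sum predicted by the
dominant eigenvalues has to exceed the size of one summand allowed by the joint
spectral radii.

\section{How to Read this Paper}

The two results needed for applications are in Section~\ref{sec:main}, and
Part~\ref{part:examples} shows how to use them. Section~\ref{sec:overview}
explains the idea of the proof and the history of the problem. The entropy
theorem behind both results is formulated in Section~\ref{sec:full}.

Part~\ref{part:proofs} contains the proofs. It uses basic ergodic and information
theory, the Berry--Esseen theorem, McDiarmid's inequality and a theorem of
Kleinbock and Margulis. The theorems of Shmerkin and Wu are not used.

\section{Main Results and a First Example}\label{sec:main}

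\subsection{Regular Sequences}
A sequence $x$ is \emph{$q$-regular} in the sense of Allouche and
Shallit~\cite{AS} if there are square matrices $A_0,\dots,A_{q-1}$, a row vector
$u$ and a column vector $v$ such that
\[
  x(n)=uA_{n_0}\dotsm A_{n_{\ell-1}}v,
\]
where $n_{\ell-1}\dots n_0$ is the $q$-ary expansion of $n$ without leading
zeros. We call this linear representation \emph{non-negative} if all its entries
are non-negative and the joint spectral radius $\rho$ of the matrices is not
zero. We then set
\[
  \alpha\coloneqq\log_q(\text{spectral radius of }C),\qquad
  \beta\coloneqq\log_q\rho .
\]
We have $\beta\le\alpha\le\beta+1$. The exponent $\alpha$ governs the summatory
function, and $\beta$ governs the individual values.

A non-negative representation is called \emph{positive} if
\begin{itemize}
\item none of the matrices $A_d$ has a zero row;
\item $C$ is irreducible, and some product of the $A_d$ has a column without
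zeros; and
\item $u\ne0$, and $A_dv$ has no zero entry for $1\le d<q$.
\end{itemize}
For instance, every one-dimensional representation with positive entries is
positive.

\subsection{Products of Regular Sequences}
Throughout the paper, $r\ge2$, and $q_1,\dots,q_r\ge2$ are \emph{pairwise
multiplicatively independent} integers. This means that $\log q_i/\log q_{i'}$
is irrational for $i\neq i'$.

\begin{theorem}\label{thm:regular}
For $1\le i\le r$, let $x_i$ be a $q_i$-regular sequence with a non-negative
linear representation and exponents $\alpha_i$ and $\beta_i$. Set
\[
  \gamma\coloneqq\alpha_1+\dots+\alpha_r-(r-1),\qquad
  \beta\coloneqq\beta_1+\dots+\beta_r.
\]
\begin{enumerate}
\item For every $\varepsilon>0$, we have
\[
  \sum_{n<N}x_1(n)\dotsm x_r(n)=O\bigl(N^{\max\{\gamma,\beta,0\}+\varepsilon}\bigr).
\]
\item If all representations are positive and $\gamma>\max\{\beta,0\}$, then
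\[
  \sum_{n<N}x_1(n)\dotsm x_r(n)=N^{\gamma+o(1)}\qquad\text{as $N\to\infty$.}
\]
\end{enumerate}
\end{theorem}

The first part is proved in Section~\ref{sec:upper} and the second in
Section~\ref{sec:lower}. The second part needs some positivity assumption. For
example, the indicator sequence of the even numbers is $2$-regular, that of the
odd numbers is $3$-regular, and their product vanishes.

\begin{example}
Let $x_p(n)$ be the number of entries in row $n$ of Pascal's triangle which are
not divisible by the prime $p$. By Lucas's theorem, $x_p$ has a one-dimensional
representation with $A_d=d+1$. Its exponents are $\log_p\binom{p+1}{2}$ and $1$.
As $\log_23+\log_36-1=2.2158\ldots>2$, we obtain
\[
  \sum_{n<N}x_2(n)x_3(n)=N^{2.2158\ldots+o(1)}.
\]
\end{example}

\subsection{Restricted Digits}
Let $D_i\subseteq\{0,\dots,q_i-1\}$ be non-empty, and set
\[
  \delta_i\coloneqq\log_{q_i}\abs{D_i},\qquad
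  \delta\coloneqq\delta_1+\dots+\delta_r-(r-1).
\]
We write $n<N$ with $\ceil{\log_{q_i}N}$ digits in base $q_i$, using leading
zeros if necessary. A digit is \emph{exceptional} if it is not in $D_i$. Let
$B_\varepsilon(N)$ be the number of $n<N$ with at most $\varepsilon\log N$
exceptional digits in each of the $r$ bases.

\begin{theorem}\label{thm:digits}
Let $\eta>0$.
\begin{enumerate}
\item There is an $\varepsilon>0$ such that
$B_\varepsilon(N)=O(N^{\max\{\delta,0\}+\eta})$.
\item If $\delta>0$, then for every $\varepsilon>0$ we have
$B_\varepsilon(N)\ge N^{\delta-\eta}$ for all sufficiently large $N$.
\end{enumerate}
\end{theorem}

\begin{remark}
We give no rate for the terms $o(1)$, and we do not obtain periodic fluctuations
as in~\cite{HK}. The lower bound does not produce integers without any
exceptional digit.
\end{remark}

\section{Overview of the Proof}\label{sec:overview}

\subsection{Heuristic Approach}
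A random $n<N$ has all its $q_i$-ary digits in $D_i$ with probability about
$N^{\delta_i-1}$. If these events were independent, then $N^\delta$ integers
would satisfy all of them. In Theorem~\ref{thm:regular}, the sum of $x_i$ is
essentially carried by $N^{\delta_i}$ integers on which $x_i$ has size
$N^{\alpha_i-\delta_i}$, for some $\delta_i\ge\alpha_i-\beta_i$. Thus
$\gamma>\beta$ implies $\delta>0$, and the predicted sum is $N^\gamma$.

\subsection{High Level Overview of the Proof}
We read the digits of $n$ in all bases simultaneously, starting with the most
significant ones. At each moment, we truncate $n$ in each base at roughly the
same order of magnitude. The normalised differences between these truncations
form a vector $t\in\R^{r-1}$, which we call the \emph{offset}. Together with the
future digits in the first base, it determines the future digits in the other
bases.

Our key result says that if the digits of a random integer keep branching, then
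its offset has full entropy dimension. The upper bounds follow at once. Of the
entropy available in the $r$ expansions, $r-1$ units are taken up by the offset,
and only the rest is left for the choice of $n$.

For the lower bounds, we construct $n$ block by block. For almost all offsets,
there are many blocks which are admissible in all bases. The difficulty is that
the offset is dictated by our earlier choices, so it might always fall into the
small exceptional set. We therefore choose among the admissible blocks at random.
The key result then applies to this random construction and shows that
exceptional offsets are rare.

\subsection{Relation to Previous Work}
For one base, the asymptotic theory is due to Dumas~\cite{Dumas} and to Heuberger
and Krenn~\cite{HK}. For several bases, Gelfond asked for the joint distribution
of sums of digits in residue classes. This was settled for coprime bases by
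B\'esineau and by Kim~\cite{Kim}. Those results concern bounded sequences and
integers with typical digits.

Upper bounds for sparse sets belong to the circle of Furstenberg's intersection
conjecture~\cite{Furstenberg}. It was proved by Shmerkin~\cite{Shmerkin} and by
Wu~\cite{Wu}; see Austin~\cite{Austin} for another proof, and Glasscock, Moreira
and Richter~\cite{GMR} for the transfer to integers. For $r=2$, the upper bounds
in Theorems~\ref{thm:regular} and~\ref{thm:digits} follow from this work and are
not claimed as new. For more than two bases, there are results on slices by
hyperplanes due to Corso and Shmerkin~\cite{CS}, and partial or conditional
results on intersections due to Burrell and Yu~\cite{BY}.

Lower bounds go back to Erd\H{o}s, Graham, Ruzsa and Straus~\cite{EGRS}, who
found integers with small digits in two bases. Croot, Mousavi and
Schmidt~\cite{CMS} and Bloom and Croot~\cite{BC} allow a small proportion of
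exceptional digits, as we do. They treat any number of bases, provided that the
bases are sufficiently large. To the best of our knowledge, the upper bounds for
$r\ge3$ and the lower bounds with the optimal exponent for all $r\ge2$ are new.

Several ideas of the proof are borrowed. The passage to a stationary process is
Furstenberg's~\cite{Furstenberg}. The identity~\eqref{eq:conservation} is a form
of dimension conservation in the spirit of Furstenberg and of Ledrappier and
Young. The use of the Berry--Esseen theorem on each scale of a repeated sum is
taken from Hochman's inverse theorem~\cite{Hochman}. Chains of conditionally
independent copies occur in Tao's entropy version of the
Balog--Szemer\'edi--Gowers lemma~\cite{Tao}. The enlargement of a set in the
Hamming metric is the blowing-up lemma of information theory.

\section{Full Results: Digit Processes}\label{sec:full}

\subsection{Definitions and Notations}
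Let $Q$ be a power of $q_1$, and set $\lambda\coloneqq\log Q$ and
$s\coloneqq r-1$. Vectors in $\R^s$ are indexed by $2\le i\le r$. All operations
on them, including products and floors, are componentwise.

\begin{itemize}
\item Let $\omega\coloneqq(\log_{q_i}Q)_i$. Let $\Gamma$ be the closure of
$\Z\omega$ in $\T^s=\R^s/\Z^s$.
\item For $\varphi\in\Gamma$, set
\[
  \theta(\varphi)\coloneqq\bigl(q_i^{-\{\varphi_i\}}\bigr)_i,\qquad
  M(\varphi)\coloneqq Q\,\frac{\theta(\varphi+\omega)}{\theta(\varphi)}
  =\bigl(q_i^{\floor{\{\varphi_i\}+\omega_i}}\bigr)_i .
\]
We abbreviate $\theta_j\coloneqq\theta(\varphi+j\omega)$ and
$M_j\coloneqq M(\varphi+j\omega)$.
\item Let $\Omega$ be the compact space of all $(\varphi,(\xi_j)_{j\in\Z})$ with
$\varphi\in\Gamma$ and $\xi_j=(a_j,y_j)\in\Z\times\Z^s$, where $0\le a_j<Q$ and
$0\le y_{j,i}<q_iQ$. The \emph{shift} maps $\varphi$ to $\varphi+\omega$ and
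$(\xi_j)_j$ to $(\xi_{j+1})_j$.
\end{itemize}

A \emph{digit process} is a shift-invariant probability measure $\mu$ on $\Omega$
such that $y_j<M_j$ almost surely. Under any digit process, $\varphi$ follows the
Haar measure of $\Gamma$. We think of $a_j$ as a $Q$-ary digit and of $y_{j,i}$
as the block of $q_i$-ary digits of the same order of magnitude. The tails and
the \emph{offset} are
\[
  X_j\coloneqq\sum_{e\ge0}\frac{a_{j+e}}{Q^{e+1}},\qquad
  Y_j\coloneqq\sum_{e\ge0}\frac{y_{j+e}}{M_j\dotsm M_{j+e}},\qquad
  t_j\coloneqq Y_j-\theta_jX_j\in[-1,1]^s .
\]

Let $\calP$ be the $\sigma$-algebra generated by $\varphi$ and $(\xi_e)_{e<0}$.
Let $\calF_j$ be the one generated by $\varphi$, $(\xi_e)_{e<j}$ and $t_j$. We
write $H$ for Shannon entropy and $[t]_D\coloneqq\floor{Q^Dt}$, and we set
\[
  h\coloneqq H(\xi_0\mid\calP),\qquad h'\coloneqq H(\xi_0\mid\calF_0),\qquad
  E(D)\coloneqq H([t_0]_D\mid\calP).
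\]
A digit process is \emph{branching} if $\Var(X_0\mid\calF_0)>0$ almost surely.

\subsection{The Entropy of the Offset}

\begin{theorem}\label{thm:dichotomy}
For every digit process, the limit $\kappa\coloneqq\lim_{D\to\infty}E(D)/D$
exists and is at most $s\lambda$. We have
$H([t_0]_D\mid\varphi)=\kappa D+o(D)$ and
\begin{equation}\label{eq:conservation}
  h=\kappa+h'.
\end{equation}
If the process is branching, then $\kappa=s\lambda$.
\end{theorem}

This theorem is proved in Section~\ref{sec:dichotomy}. By
Lemma~\ref{lem:split}, every digit process splits into a branching part and a
part with $h'=0$.

\part{Examples}\label{part:examples}

\section{Central Binomial Coefficients}
Graham asked whether $\binom{2n}{n}$ is coprime to $105$ for infinitely many $n$;
see~\cite{EGRS}. Pomerance~\cite{Pomerance} gives a heuristic count of such $n$.

\begin{corollary}\label{cor:graham}
Let $p_1,\dots,p_r$ be distinct odd primes, let $\varepsilon>0$, and set
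\[
  \delta\coloneqq\sum_{1\le i\le r}\log_{p_i}\frac{p_i+1}{2}-(r-1).
\]
The number of $n<N$ such that $\binom{2n}{n}$ is coprime to $p_1\dotsm p_r$ is
$O(N^{\max\{\delta,0\}+\varepsilon})$.

If $\delta>0$ and $N$ is large, then for at least $N^{\delta-\varepsilon}$
integers $n<N$, the largest divisor of $\binom{2n}{n}$ composed of
$p_1,\dots,p_r$ is at most $n^\varepsilon$.
\end{corollary}

For $3$, $5$, $7$, we have $\delta=0.0259\ldots$, which is the heuristic
exponent. So Graham's question, which remains open, has a positive answer up to
a factor $n^{o(1)}$. For $3$, $5$, $7$, $11$, we have $\delta<0$. Hence only
$N^{o(1)}$ integers $n<N$ make $\binom{2n}{n}$ coprime to $1155$.

\begin{proof}
By Kummer's theorem, the exponent of $p$ in $\binom{2n}{n}$ is the number of
carries in the addition $n+n$ in base $p$. There is no carry if and only if all
digits are at most $(p-1)/2$. So the first claim follows from
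Theorem~\ref{thm:digits}(1).

For the second claim, we use the bases $p_i^\ell$ for a large $\ell$. Let $D_i$
consist of the blocks of $\ell$ digits which are all at most $(p_i-1)/2$, except
for the blocks $0$ and $(p_i^\ell-1)/2$. This changes $\delta$ by $o(1)$ as
$\ell\to\infty$. A block in $D_i$ never passes on a carry, and it contains no
carry unless it receives one. Thus each exceptional block causes at most $2\ell$
carries. As $0\notin D_i$, integers with few exceptional blocks are at least
$\sqrt N$. We now apply Theorem~\ref{thm:digits}(2) with a sufficiently small
$\varepsilon$.
\end{proof}

\section{Binary and Ternary Sums of Digits}
Let $s_q$ be the $q$-ary sum of digits. Typically, $s_3(n)$ is about $1.26$ times
$s_2(n)$. De la Bret\`eche, Stoll and Tenenbaum~\cite{BST} bounded the number of
$n<N$ with $s_2(n)\sim s_3(n)$ from below by a power of $N$.
Spiegelhofer~\cite{Spiegelhofer} found infinitely many exact collisions; see
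also~\cite{DS,Jelinek}. We determine the exponent for the first of these
problems. Set
\[
  \gamma_0\coloneqq\min_{z\in\R}
  \bigl(\log_2(1+e^{z})+\log_3(1+e^{-z}+e^{-2z})-1\bigr)=0.9815\ldots
\]

\begin{corollary}
Let $\eta>0$. If $\varepsilon>0$ is small enough and $N$ is large in terms of
$\varepsilon$, then the number of $n<N$ with
$\abs{s_2(n)-s_3(n)}\le\varepsilon\log N$ lies between $N^{\gamma_0-\eta}$ and
$N^{\gamma_0+\eta}$.
\end{corollary}

\begin{proof}
The minimum is attained at $z=0.196\ldots$. For the upper bound, we apply
Theorem~\ref{thm:regular}(1) to $e^{zs_2(n)}$ and $e^{-zs_3(n)}$. Here
$\gamma=\gamma_0$ and $\beta=z/\log2<\gamma_0$.

For the lower bound, we give the binary digit $d$ a probability proportional to
$e^{zd}$, and the ternary digit $d$ a probability proportional to $e^{-zd}$. Let
$m_2$ and $m_3$ be the means of these distributions. Minimality of $z$ says that
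$m_2/\log2=m_3/\log3$. It follows that the two entropies, taken to the bases $2$
and $3$ respectively, add up to $1+\gamma_0$. Now we apply
Theorem~\ref{thm:digits}(2) in the bases $2^\ell$ and $3^\ell$. As digit sets, we
take the blocks whose digit sums are within $\ell^{2/3}$ of $\ell m_2$ and
$\ell m_3$. Then $\delta\ge\gamma_0-o(1)$ as $\ell\to\infty$, and the claim
follows.
\end{proof}

\section{Pascal's Rhombus}
Let $x(n)$ be the number of odd entries in row $n$ of Pascal's rhombus. Heuberger
and Krenn~\cite{HK} give a $2$-linear representation with $u=(1,0,0,0,0)$,
$v=(0,1,1,0,2)^\top$ and
\[
  A_0=\begin{pmatrix}1&0&0&1&0\\0&0&1&0&0\\0&1&0&1&0\\2&0&0&0&0\\0&0&2&0&0\end{pmatrix},
  \qquad
  A_1=\begin{pmatrix}0&0&1&0&0\\0&1&0&0&1\\1&0&0&0&1\\0&0&2&0&0\\0&2&0&0&0\end{pmatrix}.
\]
They show that its exponents are $\log_2(3+\sqrt{17})-1$ and $1$. The
representation is positive, because $A_0+A_1$ is irreducible, the third column of
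$A_1A_1A_0$ has no zeros, and $A_1v=(1,3,2,2,2)^\top$. Let $x_3(n)$ again count
the entries in row $n$ of Pascal's triangle which are not divisible by $3$. Then
Theorem~\ref{thm:regular} yields
\[
  \sum_{n<N}x(n)x_3(n)=N^{\gamma+o(1)},\qquad
  \gamma=\log_2(3+\sqrt{17})+\log_36-2=2.4634\ldots
\]

\part{Proofs}\label{part:proofs}

\section{Additional Notations and Basic Properties}

We write $I$ for mutual information and $\xi_{[j,k)}$ for
$(\xi_j,\dots,\xi_{k-1})$. The distance from a real number to the nearest integer
is denoted by $\norm{\,\cdot\,}_\T$.

\subsection{Evolution of the Offset}
For $T\ge1$, set $M^{[T]}\coloneqq M_0\dotsm M_{T-1}=Q^T\theta_T/\theta_0$. Its
$i$th component lies between $Q^T/q_i$ and $q_iQ^T$. The quantities
\[
  a^{[T]}\coloneqq Q^TX_0-X_T,\qquad y^{[T]}\coloneqq M^{[T]}Y_0-Y_T
\]
are the integers represented by the first $T$ blocks. They are functions of
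$\varphi$ and $\xi_{[0,T)}$. From the definitions, we get
\begin{equation}\label{eq:evolution}
  t_T=M^{[T]}t_0+\theta_Ta^{[T]}-y^{[T]}.
\end{equation}
Hence $\calF_T$ is generated by $\calF_0$ and $\xi_{[0,T)}$, and the chain rule
gives
\begin{equation}\label{eq:rates}
  H(\xi_{[0,T)}\mid\calP)=Th,\qquad H(\xi_{[0,T)}\mid\calF_0)=Th'.
\end{equation}

Once $\varphi$ and $\xi_{[0,T)}$ are known, \eqref{eq:evolution} leaves $O(1)$
possibilities for $[t_0]_T$. Moreover, $[t_0]_{T+D}$ and $[t_T]_D$ then determine
each other up to $O(1)$ possibilities. The constants depend only on
$q_2,\dots,q_r$. By stationarity, we conclude that
\begin{equation}\label{eq:two-facts}
\begin{aligned}
  H([t_0]_T\mid\xi_{[0,T)},\varphi)&=O(1),\\
  H([t_0]_{T+D}\mid\xi_{[0,T)},\calP)&=E(D)+O(1).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:split}
The event $\calD\coloneqq\{\Var(X_0\mid\calF_0)=0\}$ is shift-invariant up to a
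null set. If $\mu(\calD)=1$, then $h'=0$.
\end{lemma}

\begin{proof}
On $\calD\in\calF_0$, the variable $X_0$ agrees with an $\calF_0$-measurable
variable. So $X_1=QX_0-a_0$ agrees there with an $\calF_1$-measurable variable.
Thus $\calD$ is contained in its shifted version, which has the same measure.

If $\mu(\calD)=1$, then $X_0$ and $Y_0=t_0+\theta_0X_0$ are $\calF_0$-measurable.
They leave at most $2^r$ possibilities for $\xi_{[0,T)}$. So $Th'\le r\log2$ for
all $T$ by~\eqref{eq:rates}.
\end{proof}

\subsection{From Integers to Digit Processes}\label{sec:limits}
Let $0\le n<Q^J$. We define a point of $\Omega$ by $\varphi=-J\omega$ and by the
digits of $n$, as follows. For $j\in\Z$, set
\[
  U_j\coloneqq Q^{J-j},\qquad
  L_j\coloneqq\bigl(q_i^{\ceil{(J-j)\omega_i}}\bigr)_i .
\]
Then $\theta_j=U_j/L_j$ and $M_j=L_j/L_{j+1}$. We put
\[
  a_j\coloneqq\floor{n/U_{j+1}}\bmod Q,\qquad
  y_j\coloneqq\floor{n/L_{j+1}}\bmod M_j .
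\]
We have $X_j=\{n/U_j\}$ and $Y_j=\{n/L_j\}$, and therefore
\begin{equation}\label{eq:offset-integer}
  t_j=\bigl(U_j\floor{n/U_j}-L_j\floor{n/L_j}\bigr)/L_j .
\end{equation}
So for an integer, $t_j$ is a function of $j$ and $(\xi_e)_{e<j}$. Modulo $1$, it
is a function of $j$ and $(a_e)_{e<j}$.

Now let $n=n_J$ be random. Let $\mu_J$ be the law of the associated point,
shifted by an independent uniformly distributed $j\in\{0,\dots,J-1\}$. Let $\mu$
be a weak limit of a subsequence of $(\mu_J)_J$. It is shift-invariant, so
$\varphi$ is Haar distributed. As each $\omega_i$ is irrational, each
$\varphi_i$ is uniformly distributed. Thus $\theta_j$, $M_j$ and $t_j$ are
continuous $\mu$-almost everywhere, and $\mu$ is a digit process.

A \emph{test partition} is a finite partition of $\Omega$ with $\mu$-null
boundaries which is generated by finitely many $\xi_e$ with $e<0$ and by finite
partitions of the ranges of $\varphi$ and $t_0$. There is an increasing sequence
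of test partitions which generates $\calF_0$.

\begin{lemma}\label{lem:semicontinuity}
Along the subsequence defining $\mu$, we have $\limsup H(n_J)/J\le h'$.
\end{lemma}

\begin{proof}
Let $\calQ$ be a test partition. By~\eqref{eq:offset-integer}, the cell of
$\calQ$ at time $j$ is a function of $j$ and $(\xi_e)_{e<j}$. Hence
\[
  H(n_J)=\sum_{0\le j<J}H(\xi_j\mid\xi_{[0,j)})\le J\,H_{\mu_J}(\xi_0\mid\calQ).
\]
We let $J\to\infty$ and then refine $\calQ$.
\end{proof}

\section{The Entropy of the Offset: Proof of Theorem~\ref{thm:dichotomy}}
\label{sec:dichotomy}

\subsection{A Diophantine Lemma}
This is the only place where the independence of $q_i$ and $q_{i'}$ for
$i,i'\ge2$ is used. We need the following case of a theorem of Kleinbock and
Margulis~\cite{KM}. Let $f_1,\dots,f_s$ be real analytic on an interval, and let
$1,f_1,\dots,f_s$ be linearly independent over $\R$. Then for almost every $z$
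and every $\eta>0$, there is a $c>0$ such that
\[
  \max_i\norm{bf_i(z)}_\T\ge cb^{-1/s-\eta}\qquad\text{for all integers $b\ge1$.}
\]

\begin{lemma}\label{lem:diophantine}
Let $\eta>0$ and $m\ge1$. As $D\to\infty$, the Haar measure of the set of
$\varphi\in\Gamma$ with
\begin{equation}\label{eq:diophantine}
  \max_i\norm{b\,\theta(\varphi)_i}_\T>Q^{-(1+\eta)D}
  \qquad\text{for all $1\le b\le mQ^{sD}$}
\end{equation}
tends to $1$.
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak g\subseteq\R^s$ of $\Gamma$ is spanned by rational
vectors. For each $i$, there is a rational $w\in\mathfrak g$ with $w_i\ne0$,
because $\omega_i$ is irrational. For this $w$ and every $i'\ne i$,
multiplicative independence gives $w_i\log q_i\ne w_{i'}\log q_{i'}$. A real
vector space is not a finite union of proper subspaces. So there is a
$w\in\mathfrak g$ such that the numbers $w_i\log q_i$ are non-zero and distinct.

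For every $\varphi$, the curve $z\mapsto\theta(\varphi+zw)$ is piecewise of the
form $(c_ie^{-zw_i\log q_i})_i$ with $c_i>0$. The theorem of Kleinbock and
Margulis applies to each piece. By Fubini's theorem, its conclusion holds for
$\theta(\varphi)$ for almost every $\varphi$. Each such $\varphi$
satisfies~\eqref{eq:diophantine} for all large $D$.
\end{proof}

\subsection{Digits of Long Sums}

\begin{lemma}\label{lem:clt}
Let $\eta,\vartheta>0$. There are an integer $g\ge1$, an even integer $m\ge2$ and
an $\eta'>0$ with the following property.

Let $R_1,\dots,R_m$ be random variables in $[-1,1]$. Assume that their joint law
is within total variation distance $\eta'$ of a product law on $[-1,1]^m$ whose
variances add up to at least $\vartheta m$. Let $R$ be a random variable with
$\abs{R-x-\sum_lR_l}\le1$ for a constant $x$. Then
\[
  H\bigl(\floor{R/Q^g}\bigm|\floor{R/Q^{g+1}}\bigr)\ge\lambda-\eta .
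\]
\end{lemma}

\begin{proof}
At a cost of $\eta'$ in total variation, we may assume that the $R_l$ follow the
product law. Let $Z$ be normal with the same mean and the same variance
$\sigma^2\ge\vartheta m$ as $x+\sum_lR_l$. The centred third absolute moments of
the $R_l$ add up to at most $2\sigma^2$. By the Berry--Esseen theorem, the
distribution functions of $R$ and $Z$ differ by $O(1/\sigma)$.

For $K\ge1$, the interval of radius $K\sigma$ around the mean meets
$O(K\sigma/Q^g+1)$ intervals of the grid $Q^g\Z$. Hence the laws of
$\floor{R/Q^g}$ and $\floor{Z/Q^g}$ have total variation distance
\[
  O\bigl(KQ^{-g}+K^{-2}+\sigma^{-1}+\eta'\bigr).
\]

For $Z$ in place of $R$ and for fixed $g$, the conditional entropy in question
tends to $\lambda$ as $\sigma\to\infty$, uniformly in the mean. It is the
conditional entropy of a digit with $Q$ values. It is therefore uniformly
continuous in the total variation distance, with a modulus depending only on $Q$.
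We choose $K$, $g$, $m$ and $\eta'$ in this order.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dichotomy}}

\begin{proof}[Overview of the Proof]
By~\eqref{eq:evolution}, the offset at time $T$ is the magnified offset at time
$0$, translated by $\theta_Ta^{[T]}$ modulo $1$. By stationarity, this
translation does not increase the entropy. We iterate the translation and its
inverse $m$ times, using almost independent copies of $a^{[T]}$. The alternating
sum $S$ of these copies has almost maximal entropy because the process branches.
By Lemma~\ref{lem:diophantine}, so does $\theta_TS$ modulo $1$. Hence the offset
must have had almost maximal entropy from the start.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
We proceed in six steps.

\step{Existence of $\kappa$}
By~\eqref{eq:two-facts}, we have
\[
  E(T+D)-E(T)=H([t_0]_{T+D}\mid[t_0]_T,\calP)\ge E(D)-O(1).
\]
So $\kappa$ exists by Fekete's lemma, and clearly $\kappa\le s\lambda$.
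Furthermore,
\[
  0\le H([t_0]_D\mid\varphi)-E(D)
  \le H(\xi_{[0,D)}\mid\varphi)-H(\xi_{[0,D)}\mid\calP)+O(1)=o(D),
\]
because $h$ is the entropy rate of $(\xi_j)_j$ given $\varphi$.

\step{Conservation of Entropy}
By~\eqref{eq:rates}, we have $I(\xi_{[0,T)};t_0\mid\calP)=T(h-h')$. This is the
limit as $D\to\infty$ of
\[
  I(\xi_{[0,T)};[t_0]_{T+D}\mid\calP)=E(T+D)-E(D)+O(1).
\]
Taking Ces\`aro means over $D$ gives $T(h-h')=T\kappa+O(1)$. Letting
$T\to\infty$ proves~\eqref{eq:conservation}.

\step{Parameters}
From now on, the process is branching. Let $0<\eta<\min\{1/5,\lambda\}$. Choose
$\vartheta>0$ such that $\Var(X_0\mid\calF_0)\ge16\vartheta$ with probability at
least $1-\eta$. Take $g$, $m$ and $\eta'$ from Lemma~\ref{lem:clt}. Choose an
integer $k$ with $mQ^{-k}\le1$ and $Q^{-k}\le\sqrt{2\vartheta}$. These parameters
are fixed, while $D\to\infty$ and $T\coloneqq sD$.

Let $\calC$ be the $\sigma$-algebra generated by $\calP$ and $[t_0]_T$, and set
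\[
  W\coloneqq\xi_{[0,T)},\qquad F\coloneqq\floor{Q^DM^{[T]}t_0},\qquad
  G\coloneqq[t_T]_D .
\]
By~\eqref{eq:evolution}, we have
\begin{equation}\label{eq:FG}
  G=F+Q^D(\theta_Ta^{[T]}-y^{[T]})+O(1).
\end{equation}
Given $\varphi$, the variables $F$ and $[t_0]_{T+D}$ determine each other up to
$O(1)$ possibilities. Thus the first step and~\eqref{eq:two-facts} give
\begin{align*}
  H(F\mid\calC)&=E(T+D)-E(T)+O(1)=\kappa D+o(D),\\
  H(G\mid\calC)&\le H(G\mid\varphi)=\kappa D+o(D),\\
  H(F\mid W,\calC)&=H(G\mid W,\calC)+O(1)=E(D)+O(1).
\end{align*}
Consequently,
\begin{equation}\label{eq:almost-independent}
  I(W;F\mid\calC)=o(D),\qquad I(W;G\mid\calC)=o(D).
\end{equation}

\step{A Chain of Copies}
Conditionally on $\calC$, we construct variables $V_0,W_1,V_1,\dots,W_m,V_m$ as
follows. The variable $V_0$ is a copy of $F$. For odd $l$, we draw $(W_l,V_l)$
from the law of $(W,G)$ given $F=V_{l-1}$. For even $l$, we draw it from the law
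of $(W,F)$ given $G=V_{l-1}$. In both cases, the draw is independent of all
earlier variables given $V_{l-1}$ and $\calC$.

Each $W_l$ is a copy of $W$, and $V_m$ is a copy of $F$.
By~\eqref{eq:almost-independent},
\[
  H(W_l\mid V_0,W_1,\dots,W_{l-1},\calC)\ge H(W_l\mid V_{l-1},\calC)
  =H(W\mid\calC)-o(D).
\]
Summing over $l$ yields
\begin{equation}\label{eq:total-correlation}
  \sum_{1\le l\le m}H(W_l\mid\calC)-H(W_1,\dots,W_m\mid V_0,\calC)=o(D).
\end{equation}
Let $a^{[T]}_l$ be the value of $a^{[T]}$ for the word $W_l$, and set
\[
  S\coloneqq\sum_{1\le l\le m}(-1)^{l-1}a_l^{[T]} .
\]

\step{Upper Bound for the Entropy of $S$}
By~\eqref{eq:FG}, we have
\[
  Q^{-D}(V_m-V_0)\equiv\theta_TS+O(mQ^{-D})\pmod{\Z^s}.
\]
Two possible values of $S$ differ by at most $mQ^{sD}$. Suppose that
$\varphi+T\omega$ satisfies~\eqref{eq:diophantine}. Then the possible points
$\theta_TS$ are $Q^{-(1+\eta)D}$-separated in $\T^s$. So $V_0$ and $V_m$ leave
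$O(m^sQ^{\eta sD})$ possibilities for $S$. By Lemma~\ref{lem:diophantine}, the
remaining $\varphi$ have probability $o(1)$, and for them we use the trivial
entropy bound $O(D)$. We obtain
\begin{equation}\label{eq:S-upper}
  H(S\mid V_0,\calC)\le H(V_m\mid\calC)+\eta s\lambda D+o(D)
  =(\kappa+\eta s\lambda)D+o(D).
\end{equation}

\step{Lower Bound for the Entropy of $S$}
We use the same interval notation for subwords of $W_l$ as for $\xi$. Let
$\calG_e$ be generated by $\calC$, $V_0$ and all prefixes $W_{l,[0,e)}$. For
$0\le e<T$, set
\[
  \Delta_e\coloneqq\sum_lH(W_{l,e}\mid W_{l,[0,e)},\calC)
  -H\bigl((W_{l,e})_l\bigm|\calG_e\bigr)\ge0 .
\]
By~\eqref{eq:total-correlation} and the chain rule, $\sum_e\Delta_e=o(T)$.

For $0\le e\le T-k$, let $\pi_{l,e}$ be the conditional law of $W_{l,[e,e+k)}$
given $\calC$ and $W_{l,[0,e)}$. Consider the joint law of these $m$ subwords
given $\calG_e$. Its expected Kullback--Leibler divergence from
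$\bigotimes_l\pi_{l,e}$ is $\Delta_e+\dots+\Delta_{e+k-1}$. By Pinsker's
inequality, the two laws are therefore within total variation distance $\eta'$
with probability $1-o(1)$, on average over $e$.

Let $R_l\in[-1,1]$ be $(-1)^{l-1}$ times the $Q$-ary fraction formed by the $k$
digits $a$ in $W_{l,[e,e+k)}$. We estimate its variance under $\pi_{l,e}$. Both
$\calC$ and $\xi_{[0,e)}$ are $\calF_e$-measurable, so
\[
  \Var(X_e\mid\xi_{[0,e)},\calC)
  \ge\E\bigl(\Var(X_e\mid\calF_e)\bigm|\xi_{[0,e)},\calC\bigr).
\]
By Markov's inequality, the right-hand side is at least $8\vartheta$ with
probability at least $1-2\eta$. Truncating $X_e$ after $k$ digits changes its
standard deviation by at most $Q^{-k}\le\sqrt{2\vartheta}$. So $R_l$ has variance
at least $2\vartheta$ under $\pi_{l,e}$ with probability at least $1-2\eta$. By
Markov's inequality again, this holds for at least half of the indices $l$ with
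probability at least $1-4\eta$.

The number $S/Q^{T-e}$ differs from $\sum_lR_l$ by a $\calG_e$-measurable
quantity and an error of at most $mQ^{-k}\le1$. Thus Lemma~\ref{lem:clt} applies
conditionally on $\calG_e$, with probability at least $1-4\eta-o(1)$ on average
over $e$. Write $S_e\coloneqq\floor{S/Q^{T-e+g}}$. As $S_{e-1}$ is a function of
$S_e$, and as conditioning reduces entropy, we get
\begin{equation}\label{eq:S-lower}
\begin{aligned}
  H(S\mid V_0,\calC)&\ge\sum_{0\le e\le T-k}H(S_e\mid S_{e-1},\calG_e)\\
  &\ge(1-4\eta)(\lambda-\eta)sD-o(D).
\end{aligned}
\end{equation}
Comparing~\eqref{eq:S-upper} with~\eqref{eq:S-lower} gives
$\kappa\ge(1-4\eta)(\lambda-\eta)s-\eta s\lambda$. We let $\eta\to0$.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:regular}(1)]
We use the sum of the entries as a submultiplicative norm on non-negative
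matrices. For the $i$th representation, the norms of all products of length
$\ell$ add up to the norm of $C^\ell$, which is $q_i^{\ell(\alpha_i+o(1))}$. Each
of them is at most $q_i^{\ell(\beta_i+o(1))}$.

\step{Weights}
Let $\varepsilon>0$, and let $Q$ be a large power of $q_1$. Given $\varphi$, the
$i$th component of $\xi_0=(a_0,y_{0,2},\dots,y_{0,r})$ encodes a word of
$\log_{q_i}Q+O(1)$ digits in base $q_i$. Let $e^{f_i}$ be the maximum of
$Q^{\beta_i-1}$ and the norm of the corresponding matrix product. If $Q$ is large
enough, then for every $\varphi$ we have
\begin{equation}\label{eq:weights}
  f_i\le(\beta_i+\varepsilon)\lambda,\qquad
  \sum_{\text{words}}e^{f_i}\le Q^{\alpha_i+\varepsilon}.
\end{equation}
Set $f\coloneqq f_1+\dots+f_r$. For every digit process, $f$ is bounded and
continuous almost everywhere.

\step{Passage to a Digit Process}
Set $\Sigma_J\coloneqq\sum_{Q^{J-1}\le n<Q^J}\prod_ix_i(n)$. We only need to
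consider those $J$ with $\Sigma_J>0$. Choose $n_J$ in this range with probability
proportional to $\prod_ix_i(n)$. Leading zeros only affect the first two blocks,
so submultiplicativity gives
\[
  \log\Sigma_J=H(n_J)+\sum_i\E\log x_i(n_J)\le H(n_J)+J\int f\,d\mu_J+O(1).
\]
We pass to a subsequence which realises $\limsup(\log\Sigma_J)/J$ and along which
$\mu_J$ converges to some $\mu$. By Lemma~\ref{lem:semicontinuity}, this limit
superior is at most $h'+\int f\,d\mu$.

\step{The Two Cases}
The event $\calD$ of Lemma~\ref{lem:split} is invariant and belongs to $\calF_0$.
So $h'+\int f\,d\mu$ is a convex combination of the same quantities for $\mu$
conditioned on $\calD$ and on its complement. In the first case, $h'=0$, and
\eqref{eq:weights} gives the bound $(\beta+r\varepsilon)\lambda$.

In the second case, the process is branching. Theorem~\ref{thm:dichotomy} gives
\[
  h'=h-s\lambda
  \le H(a_0\mid\varphi)+\sum_{2\le i\le r}H(y_{0,i}\mid\varphi)-s\lambda .
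\]
By Gibbs' inequality and~\eqref{eq:weights}, the entropy of the $i$th component
plus $\int f_i\,d\mu$ is at most $(\alpha_i+\varepsilon)\lambda$. So we get the
bound $(\gamma+r\varepsilon)\lambda$.

Hence $\Sigma_J\le Q^{J(\max\{\gamma,\beta\}+r\varepsilon+o(1))}$. Summing over
$J$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:digits}(1)]
For $0<\tau<1$, let $x_i$ have the one-dimensional representation with $A_d=1$
for $d\in D_i$ and $A_d=\tau$ otherwise. Then $\beta=0$, and $\gamma\to\delta$ as
$\tau\to0$. Every integer counted by $B_\varepsilon(N)$ satisfies
$\prod_ix_i(n)\ge\tau^{r\varepsilon\log N}$. We choose first $\tau$ and then
$\varepsilon$ small, and we apply Theorem~\ref{thm:regular}(1).
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Proof of Theorem~\ref{thm:digits}(2)}

\begin{proof}[Overview of the Proof]
We apply Theorem~\ref{thm:dichotomy} twice. First, we apply it to independent
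digits from the sets $D_i$. This shows that the offsets which admit many good
blocks are not exponentially rare. If a few exceptional digits are allowed, then
all but exponentially few offsets admit many good blocks. Second, we apply the
theorem to an integer built by choosing good blocks at random. Its offset has
bounded entropy deficiency, so it seldom lies in an exponentially small set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:digits}(2)]
We split the proof into six steps.

\step{Reductions}
As $\delta>0$, each $D_i$ has at least two elements. We may replace $q_i$ by
$q_i^\ell$ and $D_i$ by the set of blocks of $\ell$ digits from $D_i$, and we may
remove four of these blocks. This changes $\delta$ by $o(1)$ as $\ell\to\infty$,
and each exceptional block accounts for at most $\ell$ exceptional digits. So we
may assume that
\[
  D_i\subseteq\{2,\dots,q_i-3\}.
\]
Choosing $\ell$ suitably, we may also assume that the group $\Gamma$ for $Q=q_1$
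is connected. Then all powers of $q_1$ lead to the same group $\Gamma$.

Let $0<\varepsilon<\delta$. It suffices to find $N^{\delta-\varepsilon-o(1)}$
integers $n<N$ with $O(\varepsilon\log N)$ exceptional digits, where the constant
depends only on the bases.

\step{Independent Digits}
We first take $Q=q_1$. Consider the digit process in which, given $\varphi$, all
individual digits are independent and uniformly distributed on the respective
sets $D_i$. It is ergodic, by Kolmogorov's zero--one law and the ergodicity of
the rotation of $\Gamma$. The mean number of $q_i$-ary digits in $y_{0,i}$ is
$\omega_i$, so
\[
  h=(\delta_1+\dots+\delta_r)\log q_1>s\log q_1\ge\kappa .
\]
Thus $h'>0$ by~\eqref{eq:conservation}. By ergodicity and Lemma~\ref{lem:split},
the process is branching. Theorem~\ref{thm:dichotomy} now gives
\begin{equation}\label{eq:product-entropy}
  H([t_0]_k\mid\varphi)=sk\log q_1-o(k)\qquad\text{as $k\to\infty$.}
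\end{equation}

\step{Supply of Blocks}
From now on, $Q\coloneqq q_1^k$ for a large $k$. The vectors $M=M(\varphi)$ and
$\theta'\coloneqq\theta(\varphi+\omega)$ for this $Q$ coincide with $M^{[k]}$ and
$\theta_k$ of the previous step. We call the elements of
\[
  Z_\varphi\coloneqq\prod_{2\le i\le r}\Z/M_i\Z
\]
\emph{states}. A state is a string of at most $C_0k$ digits in total, where $C_0$
depends only on the bases. We have $\log\abs{Z_\varphi}=s\lambda+O(1)$.

A block $a\in\{0,\dots,Q-1\}$ is \emph{good} for $(\varphi,z)$ with
$z\in Z_\varphi$ if
\begin{itemize}
\item all its $k$ digits in base $q_1$ are in $D_1$, and
\item for all $2\le i\le r$ and $e\in\{0,1,2\}$, the block
$(z_i+\floor{\theta_i'a}+e)\bmod M_i$ has at most $2\varepsilon k+2$ exceptional
digits.
\end{itemize}
The pair $(\varphi,z)$ is \emph{rich} if it has at least $Q^{\delta-\varepsilon}$
good blocks. Set $\sigma\coloneqq\varepsilon^2/(2C_0)$. We claim that for large
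$k$ and all $\varphi$ outside a set of measure at most $\varepsilon$,
\begin{equation}\label{eq:supply}
  \abs{\{z\in Z_\varphi\colon(\varphi,z)\text{ is not rich}\}}
  \le e^{-\sigma k}\abs{Z_\varphi}.
\end{equation}

To prove this, consider the random state
$z\coloneqq(y^{[k]}-\floor{\theta'a^{[k]}})\bmod M$ for the process of the
previous step. By~\eqref{eq:evolution}, $z$ and $\varphi$ determine
$\floor{Qt_0}$ up to $O(1)$ possibilities. By~\eqref{eq:product-entropy} and
Markov's inequality, the entropy of $z$ for fixed $\varphi$ is
$\log\abs{Z_\varphi}-o(k)$, uniformly for $\varphi$ outside a set of measure at
most $\varepsilon$.

Fix such a $\varphi$. Let $Z'$ be the set of states of probability at least
$1/(2\abs{Z_\varphi})$. The set $Z'$ has probability at least $1/2$, so the
entropy of $z$ is at most
\[
  \log2+\tfrac12\log\abs{Z'}+\tfrac12\log\abs{Z_\varphi}.
\]
Hence $\abs{Z'}\ge e^{-\sigma k}\abs{Z_\varphi}$ for large $k$.

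The pair $(a^{[k]},y^{[k]})$ is uniformly distributed on a set of size
$Q^{\delta+s}e^{O(1)}$. So for each $z\in Z'$ and large $k$, there are at least
$Q^{\delta-\varepsilon}$ blocks $a$ such that neither $a$ nor
$y\coloneqq(z+\floor{\theta'a})\bmod M$ has an exceptional digit.

Let $\widetilde z$ differ from $z\in Z'$ in at most $\varepsilon k$ digits. We
show that all these $a$ are good for $(\varphi,\widetilde z)$. We add
$\widetilde z_i-z_i+e$ to $y_i$ digit by digit. At most $\varepsilon k+1$
positions receive a non-zero summand, and each summand lies between $1-q_i$ and
$q_i+1$. The digits of $y_i$ lie between $2$ and $q_i-3$. Therefore all carries
lie between $-1$ and $2$, and a position with summand zero passes on no carry.
Thus at most $2\varepsilon k+2$ digits of $y_i$ change, as required.

So all states within Hamming distance $\varepsilon k$ of $Z'$ give rich pairs. We
now use a consequence of McDiarmid's inequality~\cite{McDiarmid}. If two subsets
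of a product of $\nu$ finite sets have Hamming distance at least $d$, then the
product of their densities is at most $e^{-d^2/\nu}$. With $d=\varepsilon k$ and
$\nu\le C_0k$, this bound is at most $e^{-2\sigma k}$, and~\eqref{eq:supply}
follows.

\step{The Random Integer}
We choose the $Q$-ary digits $a_0,\dots,a_{J-1}$ of $n_J$ one after the other,
using the notations of Section~\ref{sec:limits}. At time $j$, the earlier digits
determine $\tau_j\coloneqq t_j\bmod1$ by~\eqref{eq:offset-integer}. Set
$z_j\coloneqq\floor{M_j\tau_j}\bmod M_j$. If $(\varphi+j\omega,z_j)$ is rich, we
choose $a_j$ uniformly among its good blocks. Otherwise, we choose $a_j$
uniformly among all blocks. There are always at least
$b\coloneqq Q^{\delta-\varepsilon}>1$ options.

By~\eqref{eq:evolution} and $\abs{t_{j+1,i}}<1$, we have
\[
  y_{j,i}\equiv z_{j,i}+\floor{\theta_{j+1,i}\,a_j}+e\pmod{M_{j,i}}
  \qquad\text{for some $e\in\{0,1,2\}$.}
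\]
So a rich step contributes at most $2\varepsilon k+2$ exceptional digits in each
base. Any other step contributes $O(k)$.

Let $\mu$ be a weak limit of the corresponding measures $\mu_J$. We show that
$\mu$ is branching. By~\eqref{eq:offset-integer}, the variables $t_j$ and
$(\xi_e)_{e<j}$ are determined by $j$, by $(a_e)_{e<j}$ and by
$\floor{t_j}\in\{-1,0\}^s$. So for $j\le J-T$, any prediction of
$(a_j,\dots,a_{j+T-1})$ based on them is correct with probability at most
$2^sb^{-T}$. This bound passes to $\mu$ for predictions based on a test
partition. By approximation, it holds for all $\calF_0$-measurable predictions.
On $\calD$, however, $X_0$ is known, and it has at most two expansions. Thus
$\mu(\calD)/2\le2^sb^{-T}$ for all $T$, and $\mu(\calD)=0$. By
Theorem~\ref{thm:dichotomy}, we have $\kappa=s\lambda$ for $\mu$.

\step{Equidistribution of the States}
Passing to a further subsequence, we may assume that the law of
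$(\varphi+j\omega,\tau_j,z_j,a_j)$ for uniformly distributed $j$ converges too.
Let $(\varphi,\tau,z,a)$ follow the limit law. Richness and the rule for choosing
$a_j$ depend on the first coordinate only through $M$ and the finitely many
integers $\floor{\theta_i'a'}$ with $0\le a'<Q$. These are locally constant
outside a Haar null set. Therefore, the following properties hold in the limit:
\begin{itemize}
\item $a$ and $\tau$ are independent given $(\varphi,z)$;
\item $M\tau\in z+[0,1]^s$ modulo $M$; and
\item with $\tau'\coloneqq(M\tau+\theta'a)\bmod1$, both $(\varphi,\tau)$ and
$(\varphi+\omega,\tau')$ have the law of $(\varphi,t_0\bmod1)$ under $\mu$.
\end{itemize}

We identify $\T^s$ with $[0,1)^s$ and set
$\widetilde E(D)\coloneqq H([\tau]_D\mid\varphi)$. By
Theorem~\ref{thm:dichotomy}, we have $\widetilde E(D)=s\lambda D+o(D)$. Given
$\varphi$, $z$ and $a$, the vector $[\tau']_D$ determines $[\tau]_{D+1}$ up to a
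number of possibilities which depends only on $q_2,\dots,q_r$. Hence
\begin{align*}
  \widetilde E(D+1)&\le H(z\mid\varphi)+H([\tau]_{D+1}\mid z,\varphi)\\
  &=H(z\mid\varphi)+H([\tau]_{D+1}\mid a,z,\varphi)
  \le H(z\mid\varphi)+\widetilde E(D)+O(1).
\end{align*}
Summing over $D$ shows that $H(z\mid\varphi)\ge s\lambda-O(1)$. So the expected
entropy deficiency $\E\log\abs{Z_\varphi}-H(z\mid\varphi)$ is bounded
independently of $k$.

If a random element of a finite set has entropy deficiency $\Delta$, then it lies
in a given subset of density at most $e^{-\sigma k}$ with probability at most
$(\Delta+\log2)/(\sigma k)$. By~\eqref{eq:supply}, the pair $(\varphi,z)$ fails
to be rich with probability at most $\varepsilon+O(1/(\sigma k))$. We fix $k$ so
large that this is at most $2\varepsilon$ and that $\varepsilon k\ge1$.

\step{Counting}
The last bound holds for every subsequential limit. So for large $J$, the
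expected number of steps which are not rich is at most $3\varepsilon J$. With
probability at least $1/2$, there are at most $6\varepsilon J$ such steps. In
that case, $n_J$ has $O(\varepsilon kJ)$ exceptional digits in each base. Each
integer is produced with probability at most $b^{-J}$. So there are at least
$b^J/2$ such integers below $Q^J$. We take $J=\floor{\log_QN}$ to complete the
proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regular}(2)}

\begin{proof}
By the first part of the theorem, only the lower bound remains to be shown.

\step{Weights of Blocks}
Consider one positive representation; we omit its index for the moment. For a
word $w$ of length $\ell$, let $A_w$ be the corresponding product, and let $m(w)$
be its smallest row sum. Then $A_w\mathbf1\ge m(w)\mathbf1$ for the all-ones
vector $\mathbf1$. As there are no zero rows, there is a $c>0$ with
\[
  c^\ell\le m(w)\le q^{\ell(\beta+o(1))}.
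\]

Let $w_0$ be a word such that the $j$th column of $A_{w_0}$ has no zeros. Then
$m(w_0w')\ge c'(A_{w'}\mathbf1)_j$ for some $c'>0$ and all words $w'$. As $C$ is
irreducible, it has a positive Perron eigenvector. So summing over $w'$ gives
\[
  \sum_{\abs w=\ell}m(w)\ge c'\bigl(C^{\ell-\abs{w_0}}\mathbf1\bigr)_j
  \ge c''q^{\ell\alpha}
\]
for some $c''>0$.

We sort the words into $O(\ell)$ classes such that $m$ varies by at most a factor
$2$ within each class. One class $D$ satisfies
$\abs D\min_Dm\ge q^{\ell(\alpha-o(1))}$.

\step{Conclusion}
We do this for each $i$, and we view $D_i$ as a set of digits in base
$q_i^\ell$. Write $\abs{D_i}=q_i^{\ell\delta_i}$ and
$\min_{D_i}m=q_i^{\ell\zeta_i}$. As $\ell\to\infty$, we have
\[
  \delta_i+\zeta_i\ge\alpha_i-o(1),\qquad\zeta_i\le\beta_i+o(1).
\]
Hence $\delta\ge\gamma-\beta-o(1)>0$ for large $\ell$. In particular, the sets
$D_i$ are large, and we may remove the digit $0$ from them.

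Let $n$ be counted by $B_\varepsilon(N)$. It has at most $\varepsilon\log N$
leading zeros in base $q_i^\ell$. The matrices of its leading non-zero block map
$v$ to a vector without zeros, and there are only finitely many such vectors. So
$x_i(n)$ is at least a positive constant times the product of the values $m(w)$
over the remaining blocks. This gives $x_i(n)\ge N^{\zeta_i-O(\varepsilon)}$ for
large $N$, with a constant depending on $\ell$. By Theorem~\ref{thm:digits}(2),
\[
  \sum_{n<N}x_1(n)\dotsm x_r(n)
  \ge N^{\delta+\zeta_1+\dots+\zeta_r-O(\varepsilon)}
\]
for large $N$. We let first $\varepsilon\to0$ and then $\ell\to\infty$. The
exponent then becomes at least $\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} J.-P. Allouche and J. Shallit, \emph{The ring of $k$-regular
sequences}, Theoret. Comput. Sci. \textbf{98} (1992), 163--197.

\bibitem{Austin} T. Austin, \emph{A new dynamical proof of the Shmerkin--Wu
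theorem}, J. Mod. Dyn. \textbf{18} (2022), 1--11.

\bibitem{BC} T. F. Bloom and E. Croot, \emph{Integers with small digits in
multiple bases}, preprint, 2025.

\bibitem{BST} R. de la Bret\`eche, T. Stoll and G. Tenenbaum, \emph{Somme des
chiffres et changement de base}, Ann. Inst. Fourier \textbf{69} (2019),
2507--2518.

\bibitem{BY} S. A. Burrell and H. Yu, \emph{Digit expansions of numbers in
different bases}, J. Number Theory \textbf{226} (2021), 284--306.

\bibitem{CS} E. Corso and P. Shmerkin, \emph{Dynamical self-similarity,
$L^q$-dimensions and Furstenberg slicing in $\R^d$}, preprint, 2024.

\bibitem{CMS} E. Croot, H. Mousavi and M. Schmidt, \emph{On a conjecture of
Graham on the $p$-divisibility of central binomial coefficients}, Mathematika
\textbf{70} (2024).

\bibitem{DS} M. Drmota and L. Spiegelhofer, \emph{The joint distribution of
binary and ternary digit sums}, arXiv:2501.00850.

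\bibitem{Dumas} Ph. Dumas, \emph{Joint spectral radius, dilation equations, and
asymptotic behavior of radix-rational sequences}, Linear Algebra Appl.
\textbf{438} (2013), 2107--2126.

\bibitem{EGRS} P. Erd\H{o}s, R. L. Graham, I. Z. Ruzsa and E. G. Straus,
\emph{On the prime factors of $\binom{2n}{n}$}, Math. Comp. \textbf{29} (1975),
83--92.

\bibitem{Furstenberg} H. Furstenberg, \emph{Intersections of Cantor sets and
transversality of semigroups}, in: Problems in Analysis, Princeton Univ. Press,
1970, 41--59.

\bibitem{GMR} D. Glasscock, J. Moreira and F. K. Richter, \emph{Additive and
geometric transversality of fractal sets in the integers}, J. London Math. Soc.
\textbf{109} (2024).

\bibitem{HK} C. Heuberger and D. Krenn, \emph{Asymptotic analysis of regular
sequences}, Algorithmica \textbf{82} (2020), 429--508; arXiv:1810.13178.

\bibitem{Hochman} M. Hochman, \emph{On self-similar sets with overlaps and
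inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{Jelinek} P. Jelinek, \emph{Ratio of sum of digits functions in two
bases}, arXiv:2608.14241.

\bibitem{Kim} D.-H. Kim, \emph{On the joint distribution of $q$-additive
functions in residue classes}, J. Number Theory \textbf{74} (1999), 307--336.

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous
spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148}
(1998), 339--360.

\bibitem{McDiarmid} C. McDiarmid, \emph{On the method of bounded differences},
in: Surveys in Combinatorics, Cambridge Univ. Press, 1989, 148--188.

\bibitem{Pomerance} C. Pomerance, \emph{Divisors of the middle binomial
coefficient}, Amer. Math. Monthly \textbf{122} (2015), 636--644.

\bibitem{Shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture,
self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math.
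\textbf{189} (2019), 319--391.

\bibitem{Spiegelhofer} L. Spiegelhofer, \emph{Collisions of digit sums in bases
2 and 3}, Israel J. Math. \textbf{258} (2023), 475--502.

\bibitem{Tao} T. Tao, \emph{Sumset and inverse sumset theory for Shannon
entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\bibitem{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the
intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math.
\textbf{189} (2019), 707--751.

\end{thebibliography}
\end{document}
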